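\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\length}{length}

\title{A Converse to the Gross--Stark Theorem and Derivatives of $p$-adic $L$-functions at Non-split Primes}
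\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. If the $p$-adic partial zeta functions of an abelian number field vanish at $s=0$, then their derivatives there are $p$-adic logarithms of algebraic numbers; this is the Gross--Stark theorem over $\Q$. We prove the converse, for every abelian field and with no restriction on the ramification of $p$, and we prove it separately for each Galois orbit of odd characters. As a consequence, the Ferrero--Greenberg theorem $L_p'(0,\chi\omega)\neq0$ extends to characters without a trivial zero: it holds for some member of every Galois orbit, and for every member when $\Q(\chi)$ has only one prime above $p$, in particular for all imaginary quadratic $\chi$. The derivatives are logarithms of periods of isogenies in characteristic $p$ between abelian varieties with complex multiplication. We show that these periods are transcendental by estimating an interpolation determinant along the graph of the isogeny.
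\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Previous results and the theory of Ferrero--Greenberg and Gross at split primes}

We begin with what is known in the presence of a trivial zero. Let $p$ be an odd prime, and fix embeddings of $\Qb$ into $\mathbb{C}$ and $\Qb_p$. Let $\log_p$ be the logarithm on $\Qb_p^\times$ with $\log_pp=0$, and put
$$\Lambda:=\log_p(\Qb^\times).$$
This is a $\Q$-vector space. The kernel of $\log_p$ consists of algebraic numbers, so $\log_px\in\Lambda$ if and only if $x$ is algebraic.

Let $\chi$ be an odd primitive Dirichlet character of conductor $N$, and let $\omega$ be the Teichm\"uller character. The Kubota--Leopoldt $p$-adic $L$-function satisfies
\begin{equation}\label{eq:value}
L_p(0,\chi\omega)=-(1-\chi(p))B_{1,\chi},\qquad B_{1,\chi}\neq0.
\end{equation}
It therefore vanishes at $s=0$ exactly when $p$ splits completely in the field cut out by $\chi$. In that case Ferrero and Greenberg \cite{FG} proved that $L_p'(0,\chi\omega)\neq0$. They expressed the derivative through logarithms of values of Morita's function $\Gamma_p$. By the Gross--Koblitz formula \cite{GK}, these values combine into Gauss sums, and the Baker--Brumer theorem then applies. Gross \cite{Gross} recast the resulting formula as a $p$-adic Stark conjecture, now known over all totally real fields \cite{DKV}. Over $\Q$ it implies that the derivatives at $s=0$ of the $p$-adic partial zeta functions lie in $\Lambda$ whenever these functions vanish at $s=0$.

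When $\chi(p)\neq1$, the derivative is given by the same kind of formula, but the gamma values no longer combine into Gauss sums. This leaves two questions.
\begin{enumerate}
\item[(A)] Can the derivatives still be logarithms of algebraic numbers?
\item[(B)] Can they vanish?
\end{enumerate}
We know of no published answer to either, even for imaginary quadratic characters.

The closest earlier work identifies the numbers involved. Coleman \cite{Col} showed that the gamma values are entries of Frobenius matrices of Fermat curves, and Ogus \cite{Ogus} deduced a $p$-adic Chowla--Selberg formula. See Kashio \cite{Kas} and Kahn--Otsubo \cite{KO} for further developments. The transcendence of such entries belongs to the $p$-adic period conjectures of Andr\'e \cite{Andre} and Ancona--Fr\u{a}\c{t}il\u{a} \cite{AF}. It does not follow from the $p$-adic analytic subgroup theorem \cite{FP}, which concerns logarithms of algebraic points. The complex counterparts are covered by W\"ustholz's theorem \cite{Wus}, and much stronger results on complex periods have recently been announced \cite{OAI}. We use none of these transcendence results.

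\subsection{Outline of our method at non-split primes}

If $p$ does not split completely in $\Q(\mu_N)$, then two abelian varieties $A_1,A_2$ with complex multiplication by $\Q(\mu_N)$ can have different CM types and isogenous reductions. An isogeny $f$ of the reductions respects the eigenspace decompositions of de Rham cohomology, so it has a period $b\in\Qb_p^\times$ on each eigenline. Coleman's formula expresses $\log_pb$, modulo $\Lambda$, through the derivatives $L_p'(0,\chi\omega)$. The difference of the two CM types determines which characters occur, and we arrange that only the conjugates of one given character do. Both questions then reduce to the transcendence of $b$.

Suppose that $b$ is algebraic. Then $A_1\times A_2$ carries an algebraic de Rham class $\xi$ which vanishes on the graph $C$ of $f$. We view $\xi$ as an invariant differential on a commutative algebraic group of dimension $d$, and study the leaf $\xi=0$ through the origin. Over $\mathbb{C}$ one would now use the growth of entire functions, which has no $p$-adic counterpart.

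What we use instead is that $\xi$ has an analytic primitive on the whole tube of $C$. Hence the leaf extends along a \emph{proper} variety in characteristic $p$ with trivial normal bundle. A line bundle has few sections on the infinitesimal neighborhoods of such a variety, so most polynomials of degree $D$ can be made $p$-adically very small on the leaf. This makes an interpolation determinant more divisible by $p$ than its height allows.

The outline of the transcendence proof, with a zero estimate and an interpolation determinant, is the classical one \cite{Wus,Phi,Lau}. Counting sections on infinitesimal neighborhoods goes back to Hartshorne \cite{Har}, and it is the basis of Bost's algebraicity criteria \cite{Bost}. Here we apply it to a subvariety which exists only in the special fiber.

\subsection{Main Results}

For an odd primitive character $\chi$ and $x\in\Q(\chi)$, put
$$\cD_\chi(x):=\sum_{\rho\in\Gal(\Q(\chi)/\Q)}\rho(x)\,L_p'(0,\chi^\rho\omega)\in\Q_p.$$
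For a finite abelian extension $K/\Q$, let $S$ be a finite set of primes containing $p$ and the primes ramified in $K$. For $\sigma\in\Gal(K/\Q)$, let $\zeta_S(s,\sigma)$ be the partial zeta function with the Euler factors at $S$ removed. Let $\zeta_{S,p}(s,\sigma)$ be the $p$-adic function which agrees with it at the integers $s\le0$ divisible by $p-1$.

\begin{theorem}[Theorems \ref{thm:character} and \ref{thm:converse}, Corollary \ref{cor:nonvanishing}]\label{thm:main}
Let $p$ be an odd prime.
\begin{enumerate}
\item For every odd primitive character $\chi$, we have $\cD_\chi(x)\in\Lambda$ for all $x\in\Q(\chi)$ if and only if $\chi(p)=1$.
\item For every $K$ and $S$ as above,
$$\zeta_{S,p}'(0,\sigma)\in\Lambda\ \text{ for all }\sigma\quad\Longleftrightarrow\quad\zeta_S(0,\sigma)=0\ \text{ for all }\sigma.$$
\item Every odd primitive character $\chi$ has a conjugate $\chi^\rho$ with $L_p'(0,\chi^\rho\omega)\neq0$. If $\Q(\chi)$ has only one prime above $p$, then $L_p'(0,\chi\omega)\neq0$.
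\end{enumerate}
\end{theorem}

The ``if'' in (1), the implication $\Leftarrow$ in (2), and the case $\chi(p)=1$ of (3) are the classical results recalled above.

For example, let $K$ be imaginary quadratic or a CM field of prime power conductor, and let $S$ be minimal. Then (2) says that the Gross--Stark construction yields algebraic numbers only if $p$ splits completely in $K$. If $K$ is imaginary quadratic of discriminant $-N$ and $p$ is inert, it says that $\prod_{a=1}^{N}\Gamma_p(a/N)^{\chi(a)}$ is transcendental. The last assertion of (3) covers every product of an imaginary quadratic character with a character of $p$-power order.

Thus (A) is settled in the form in which the Gross--Stark theorem is stated, namely for all $\sigma$ together. Our answer to (B) is partial: if $\Q(\chi)$ has several primes above $p$, we do not exclude that the derivative vanishes for some of the conjugates of $\chi$. We do not treat $p=2$ or base fields other than $\Q$.

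\section{Preliminaries on $p$-adic $L$-functions and crystalline periods}

Henceforth $\equiv$ denotes congruence modulo $\Lambda$. For $x,y\in\Qb_p^\times$ we write $x\sim y$ if $x/y\in\Qb^\times$, and we use the same notation for vectors which differ by a factor in $\Qb^\times$.

Fix $N\ge3$, and put $\cK=\Q(\mu_N)$ and $U=(\Z/N\Z)^\times$. For $t\in U$ let $\sigma_t:\cK\to\Qb$ be given by $\zeta\mapsto\zeta^t$ on $\mu_N$. Let $\Delta\subset U$ be the decomposition group of $p$.

\subsection{The derivative at $s=0$}

For $x\in\Q_p\setminus\Z_p$, Diamond's log gamma function \cite{Dia} is
$$G_p(x)=\Big(x-\frac12\Big)\log_px-x+\sum_{j\ge2}\frac{B_j}{j(j-1)}x^{1-j}.$$
Write $\{\cdot\}$ for the fractional part. For $t\in U\cup2U\subset\Z/N\Z$ put
$$g(t):=\begin{cases}\log_p\Gamma_p(\{t/N\})&p\nmid N,\\ G_p(\{t/N\})&p\mid N,\end{cases}$$
and for $t\in U$ put $\beta(t):=2g(t)-g(2t)$. All these numbers lie in $\Q_p$.

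\begin{proposition}\label{prop:derivative}
If $\chi$ is odd and primitive of conductor $N$, then
$$L_p'(0,\chi\omega)=\sum_{t\in U}\chi(t)g(t)+(1-\chi(p))B_{1,\chi}\log_pN.$$
\end{proposition}

For $p\nmid N$ this is \cite[Proposition 1]{FG}. For $p\mid N$ it is due to Diamond, and follows by differentiating the series in \cite[Theorem 5.11]{Was} term by term.

\subsection{De Rham cohomology and the action of the Weil group}\label{sec:crystalline}

Let $A/\Qb$ be an abelian variety with good reduction $\bar A/\overline{\mathbb{F}}_p$. Let $H(\bar A)$ be the first crystalline cohomology group of a model of $\bar A$ over a finite field $\kappa$, tensored over $W(\kappa)$ with $\Qb_p$. By Berthelot--Ogus \cite{BO} there is a canonical isomorphism
\begin{equation}\label{eq:BO}
H^1_{\dR}(A/\Qb)\otimes_{\Qb}\Qb_p\cong H(\bar A).
\end{equation}
It is compatible with homomorphisms, products, duality and conjugation by $\Gal(\Qb_p/\Q_p)$. A homomorphism $f:\bar A_1\to\bar A_2$ thus acts on de Rham cohomology with coefficients in $\Qb_p$, whether or not it lifts.

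We also use the description of these groups as rigid cohomology \cite[\S1]{Ber}. If $C\subset\bar A$ is an abelian subvariety and $]C[\ \subset A^{\mathrm{an}}$ is its tube, then $H^1_{\dR}(]C[)$ is the rigid cohomology of $C$. Restriction to the tube is the map $H(\bar A)\to H(C)$.

Let $W^+$ be the set of $\tau\in\Gal(\Qb_p/\Q_p)$ which induce $x\mapsto x^{p^k}$ on $\overline{\mathbb{F}}_p$ for some integer $k=\deg\tau\ge0$. Each $\tau$ acts on $\mu_N$ through an element $w(\tau)\in\Delta$, and every element of $\Delta$ arises in this way. With $\varphi$ the crystalline Frobenius, define
$$\Psi_\tau:=\varphi^{\deg\tau}\otimes\tau.$$
This is a $\tau$-semilinear operator on $H(\bar A)$ and its exterior powers, and it commutes with every $f^*$. The conjugate $\tau A$ has reduction $\bar A^{(p^k)}$. If $\Fr:\bar A\to\bar A^{(p^k)}$ is the relative Frobenius, then
\begin{equation}\label{eq:relative}
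\Psi_\tau(\eta)=\Fr^*(\tau\eta)\qquad\text{for }\eta\in H^1_{\dR}(A/\Qb);
\end{equation}
see \cite[\S4]{BO}.

\begin{theorem}[Deligne \cite{Del}, Blasius--Wintenberger \cite{Bla}]\label{thm:hodge}
Let $\zeta\in H^{2m}(A(\mathbb{C}),\Q(m))$ be a Hodge class. Its de Rham component $\zeta_{\dR}$ lies in $H^{2m}_{\dR}(A/\Qb)$, and $\Psi_\tau\zeta_{\dR}=p^{m\deg\tau}\zeta_{\dR}$ for all $\tau\in W^+$.
\end{theorem}

Indeed, the $p$-adic \'etale component of $\zeta$ is fixed by an open subgroup of the Galois group, and it corresponds to $\zeta_{\dR}$ under the comparison isomorphism. So $\zeta_{\dR}$ lies in the crystalline cohomology of a model over a finite field, and $\varphi\zeta_{\dR}=p^m\zeta_{\dR}$.

\subsection{CM types and the Fermat curve}\label{sec:fermat}

Let $V^-$ be the space of odd functions $U\to\Q$. For $h\in V^-$ and $t\in U$ put $h^t(x)=h(tx)$. A \emph{CM type} is an element $\Phi\in V^-$ with values $\pm\frac12$. The CM types span $V^-$.

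An abelian variety \emph{of type $\Phi$} is an abelian variety $A/\Qb$ with an embedding $\iota:\cK\to\End(A)\otimes\Q$ such that
$$H^1_{\dR}(A/\Qb)=\bigoplus_{t\in U}\Qb\,\eta_t,\qquad\iota(x)^*\eta_t=\sigma_t(x)\eta_t,$$
where $\eta_t$ is of the first kind exactly when $\Phi(t)=\frac12$. Such an $A$ exists, has good reduction, and is unique up to $\cK$-linear isogeny. We use three ways of changing the type.
\begin{itemize}
\item Replacing $\iota$ by $\iota\circ\sigma_t^{-1}$ gives the type $\Phi^t$, with $\eta_t$ as the eigenvector of index $1$.
\item If $w=w(\tau)$, then $\tau A$ has type $\Phi^{w^{-1}}$, with $\tau\eta_t$ as the eigenvector of index $wt$.
\item The dual $A^\vee$, with $x$ acting by $\iota(x)^\vee$, has type $-\Phi$, with the dual basis as eigenbasis.
\end{itemize}

On the Fermat curve $x^N+y^N=1$, consider the differentials of the second kind
$$\eta_t=x^{a}y^{a-N}\frac{dx}{x},\qquad 0<a<N,\quad a\bmod N=t\in U.$$
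Their classes span the cohomology of a factor of the Jacobian, on which $\mu_N$ acts through the coordinate $x$. The form $\eta_t$ is of the first kind exactly when $2a<N$. So this factor has type
\begin{equation}\label{eq:theta}
\Theta(t)=B(2t)-2B(t),\qquad\text{where }B(t):=\{t/N\}-\tfrac12.
\end{equation}

\begin{theorem}[Coleman {\cite[Theorems 1.7 and 3.13]{Col}}; see also \cite{Kas}]\label{thm:coleman}
Let $\tau\in W^+$ and $w=w(\tau)$. For the Fermat classes we have $\Psi_\tau\eta_t=c_t\eta_{wt}$ with $c_t\in\Qb_p^\times$, where
$$\log_pc_t\equiv-\sum_{i=1}^{\deg\tau}\beta(p^it)\quad\text{if }p\nmid N,\qquad\log_pc_t\equiv\beta(t)-\beta(wt)\quad\text{if }p\mid N.$$
\end{theorem}

We have dropped the algebraic factors in Coleman's formulas. For $p\nmid N$ he treats $\deg\tau=1$, and the general case follows by iteration because the Frobenius matrix has entries in $\Q_p$. All we shall use is that
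\begin{equation}\label{eq:shape}
\log_pc_t\equiv\sum_{m\in U}n_m\,\beta(mt)\qquad\text{with integers $n_m$ independent of $t$.}
\end{equation}

\subsection{The zero estimate}

\begin{theorem}[Philippon {\cite[Th\'eor\`eme 2.1]{Phi}}]\label{thm:philippon}
Let $G/\Qb$ be a connected commutative algebraic group, embedded as a locally closed subvariety of a projective space, and let $W\subset\Lie G$ be a subspace. There is a constant $a>0$ with the following property. Suppose that a homogeneous polynomial of degree $D\ge1$ is not identically zero on $G$, and that all its derivatives along $W$ of order at most $T$ vanish at the origin. Then there is a connected algebraic subgroup $H\neq G$ with
$$T^{\dim W/(W\cap\Lie H)}\le a\,D^{\dim G/H}.$$
\end{theorem}

\section{$p$-adic Analysis along an abelian subvariety of the special fiber}\label{sec:analysis}

Let $B/\Qb$ be an abelian variety with good reduction, and let $\xi\in H^1_{\dR}(B/\Qb)$. If $\xi$ restricts to zero on two abelian subvarieties, it does so on their sum. Hence there is a largest abelian subvariety $B_0\subset B$ on which $\xi$ vanishes. This section is devoted to the following theorem.

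\begin{theorem}\label{thm:vanishing}
Let $C\subset\bar B$ be an abelian subvariety such that $\xi$ maps to zero in $H(C)$. Then $C$ maps to zero in the reduction of $B/B_0$.
\end{theorem}

The class $\xi$ is the pullback of a class $\xi'$ on $B/B_0$ which vanishes on no nonzero abelian subvariety. A surjection of abelian varieties induces an injection on $H$, so $\xi'$ vanishes on the image of $C$ in the reduction of $B/B_0$. We may therefore assume that
$$B_0=0\qquad\text{and}\qquad c:=\dim C\ge1,$$
and we seek a contradiction. Note that $\xi\neq0$, so that $C\neq\bar B$.

\subsection{Construction of a primitive}

Let $B^\natural$ be the universal vector extension of $B$, with vector subgroup $V$. Taking de Rham classes identifies the invariant differentials on $B^\natural$ with $H^1_{\dR}(B^\natural)=H^1_{\dR}(B)$ \cite{MM}. Put
$$G:=B^\natural/(V\cap\ker\xi),\qquad d:=\dim G>c.$$
The kernel of $\pi:G\to B$ is $0$ or $\mathbb{G}_a$. The differential $\xi$ descends to $G$, and in the second case it is nonzero on $\Lie\mathbb{G}_a$. Let $W\subset\Lie G$ be the hyperplane $\xi=0$.

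\begin{lemma}\label{lem:nosubgroup}
No nonzero connected algebraic subgroup $H\subset G$ has $\Lie H\subset W$.
\end{lemma}

\begin{proof}
For such an $H$, the group $H\cap\ker\pi$ has zero Lie algebra. So $H\to\pi(H)$ is an isogeny of abelian varieties. The differential $\xi$ vanishes on $H$, so its class vanishes on $\pi(H)$. This contradicts $B_0=0$.
\end{proof}

Choose a number field $k$ over which $B$ and $\xi$ are defined. We take it so large that $B$ has good reduction at the place $v$ given by $\Qb\subset\Qb_p$, and that $C$ is defined over the residue field $\kappa$. Let $\cO$ be the ring of integers of $k_v$, with uniformizer $\varpi$ and $v(\varpi)=1$. Let $\mathcal{B}/\cO$ be the abelian scheme extending $B$.

\begin{proposition}\label{prop:model}
There are a smooth commutative group scheme $\mathcal{G}/\cO$ of finite type with generic fiber $G$, and a homomorphism $\mathcal{G}\to\mathcal{B}$ extending $\pi$, with the following properties.
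\begin{enumerate}
\item The special fiber $\mathcal{G}_\kappa$ contains an abelian subvariety $Z$ which maps isogenously onto $C$.
\item There is a function $h$ on the $\varpi$-adic completion $\mathfrak{G}$ of $\mathcal{G}$ which vanishes on the zero section and for which $dh$ is a nonzero constant multiple of $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\mathrm{Ext}^1(\mathcal{B},\mathbb{G}_a)=H^1(\mathcal{B},\cO_{\mathcal{B}})$ is a lattice in $H^1(B_{k_v},\cO_B)$. So after rescaling the coordinate on $\mathbb{G}_a$, the group $G$ extends to an extension $\mathcal{G}_0$ of $\mathcal{B}$ by $0$ or $\mathbb{G}_a$. Let $\mathcal{B}'\to\mathcal{B}$ be the dilatation of $\mathcal{B}$ in $C$ \cite[\S3.2]{BLR}. It is a smooth group scheme with generic fiber $B$, and its special fiber is an extension of $C$ by a vector group. Put $\mathcal{G}=\mathcal{G}_0\times_{\mathcal{B}}\mathcal{B}'$.

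The group $\mathcal{G}_\kappa$ is an extension of $C$ by a unipotent group, which is killed by some power $p^j$. Multiplication by $p^j$ on $\mathcal{G}_\kappa$ therefore factors through a homomorphism $C\to\mathcal{G}_\kappa$. Its composite with the projection to $C$ is $p^j$. Its image $Z$ satisfies (1).

The rigid generic fiber $\mathfrak{G}_\eta$ of $\mathfrak{G}$ maps into the tube $]C[$. By hypothesis and Section \ref{sec:crystalline}, the class of $\xi$ is zero in $H^1_{\dR}(]C[)$. So the closed form $\xi$ has class zero in $H^1_{\dR}(\mathfrak{G}_\eta)$. The first cohomology group of the complex of global differential forms always injects into de Rham hypercohomology. Hence $\xi=dh$ for a rigid function $h$ on $\mathfrak{G}_\eta$, which we normalize by $h(0)=0$. As $\mathfrak{G}$ is quasi-compact, a multiple of $h$ by a power of $\varpi$ is a function on $\mathfrak{G}$. This proves (2).
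\end{proof}

Choose an ample line bundle on $B$, defined over $k$, which extends to a relatively ample bundle on $\mathcal{B}$. Let $\cM$ be its pullback to $\mathcal{G}$. It is ample on $Z$ because $Z\to\bar B$ is finite, and on $G$ because $\pi$ is affine.

After replacing $\cM$ by a power, we find sections $X_0,\dots,X_\nu\in H^0(G,\cM)$, defined over $k$, which embed $G$ in $\mathbb{P}^\nu$ and satisfy $X_0(0)\neq0$. Multiplying them by a power of $p$, we may assume that they extend to $\mathcal{G}$. Finally, choose a $k$-basis $\partial_1,\dots,\partial_{d-1}$ of $W$ contained in $\Lie\mathcal{G}$. These are commuting invariant vector fields on $\mathcal{G}$, and $\partial_ih=0$.

Henceforth $a_1,a_2,\dots$ denote positive constants which depend only on these data.

\subsection{Sections on the infinitesimal neighborhoods of $Z$}

Let $I$ be the ideal of $Z$ in $\mathcal{G}$, so that $\varpi\in I$. Let $Z_M$ be the subscheme defined by $I^M$. The function $h$ restricts to every $Z_M$. For $D\ge1$ put
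$$Q_{D,M}:=H^0(Z_M,\cM^D)\big/h\cdot H^0(Z_M,\cM^D).$$

\begin{lemma}[Key Lemma]\label{lem:key}
For all $D\ge1$ and all $M\ge a_1$ we have
$$\length_{\cO}Q_{D,M}\le a_2D^cM^{d-c}.$$
\end{lemma}

\begin{proof}
Both $\mathcal{G}$ and $Z$ are regular. So $I/I^2$ is locally free on $Z$ of rank $r=d+1-c$, and $I^m/I^{m+1}=\Sym^m(I/I^2)$. The bundle $I/I^2$ is an extension of the conormal bundle of $Z$ in $\mathcal{G}_\kappa$ by $\cO_Z\cdot\varpi$. That conormal bundle is trivial, since $Z$ is a subgroup. Hence $I^m/I^{m+1}$ has a filtration with $\binom{m+r-1}{r-1}$ graded pieces, each isomorphic to $\cO_Z$.

As $\cM$ is ample on the abelian variety $Z$, we have $H^1(Z,\cM^D)=0$ and $\dim_\kappa H^0(Z,\cM^D)=eD^c$ for a fixed integer $e$. It follows that the restriction maps between the modules $H^0(Z_M,\cM^D)$ are surjective, and that
$$\length_{\cO}H^0(Z_M,\cM^D)=eD^c\binom{M+r-1}{r}.$$

The Taylor series of $h$ at the origin is nonzero, since $dh\neq0$. So there is a largest $\mu$ such that $h$ vanishes on $Z_\mu$, and $h$ defines a nonzero section of $I^\mu/I^{\mu+1}$. The graded algebra $\Sym(I/I^2)$ is a sheaf of domains on the integral scheme $Z$. Hence for $M>\mu$, multiplication by $h$ induces an injection $\cO_{Z_{M-\mu}}\to\cO_{Z_M}$. Thus $h\cdot H^0(Z_M,\cM^D)$ is isomorphic to $H^0(Z_{M-\mu},\cM^D)$, and
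$$\length_{\cO}Q_{D,M}=eD^c\left(\binom{M+r-1}{r}-\binom{M-\mu+r-1}{r}\right)\le a_2D^cM^{r-1}.\qedhere$$
\end{proof}

\subsection{The interpolation determinant}

Let $D$ be large. Choose monomials $P_1,\dots,P_R$ of degree $D$ in $X_0,\dots,X_\nu$ which form a basis of the span of all such monomials in $H^0(G,\cM^D)$. The Hilbert polynomial of the closure of $G$ in $\mathbb{P}^\nu$ gives
$$a_3D^d\le R\le a_4D^d.$$
For $P$ in this span and $\alpha\in\Z_{\ge0}^{d-1}$, put
$$J_\alpha(P):=\partial^\alpha\big(P/X_0^D\big)(0).$$

We apply Theorem \ref{thm:philippon}. For $H=0$ its inequality reads $T^{d-1}\le aD^d$. For $0\neq H\neq G$, Lemma \ref{lem:nosubgroup} gives $\dim W/(W\cap\Lie H)=\dim G/H$, so the inequality implies $T=O(D)$. Hence for
$$T:=\lceil a_5D^{d/(d-1)}\rceil,$$
with $a_5\ge1$ large enough, the functionals $J_\alpha$ with $|\alpha|\le T$ have no common zero other than $P=0$. We can therefore choose $\alpha_1,\dots,\alpha_R$ with $|\alpha_i|\le T$ such that
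$$\delta:=\det\big(J_{\alpha_i}(P_j)\big)_{i,j}\in k^\times.$$

\begin{lemma}\label{lem:upper}
We have $v(\delta)\le a_6RT\log T$.
\end{lemma}

\begin{proof}
Take an affine neighborhood of $0$ in $G$ on which $X_0$ does not vanish. Choose generators $x_1,\dots,x_m$ of its coordinate ring over $k$ which include the $X_i/X_0$. Each $\partial_ix_j$ is a fixed polynomial in $x_1,\dots,x_m$.

By induction on $|\alpha|$, the derivative $\partial^\alpha$ of a monomial of degree at most $D$ in the $x_j$ is given by a polynomial of degree at most $D+a_7|\alpha|$. Its coefficients become integral after multiplication by the $|\alpha|$-th power of a fixed integer. At each archimedean place, the sum of their absolute values is at most $(a_8(D+|\alpha|))^{|\alpha|}$.

Now evaluate at $0$ and recall that $D\le T$. The entries of $\delta$ have a common denominator of size $e^{O(T)}$, and all their conjugates have size $e^{O(T\log T)}$. Since $\log R=O(\log T)$, the number $\delta$ has a denominator and conjugates of size $e^{O(RT\log T)}$. The product formula gives the lemma.
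\end{proof}

\begin{lemma}\label{lem:lower}
For every integer $M>\max(T,a_1)$ we have
$$v(\delta)\ge RM-a_2D^cM^{d-c}-a_9RT.$$
\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the completed local ring of $\mathcal{G}$ at the origin of $\mathcal{G}_\kappa$, with maximal ideal $\mathfrak{m}$. Let $\epsilon:\mathcal{A}\to\cO$ be evaluation on the zero section. The $\partial_i$ act on $\mathcal{A}$ and send $\mathfrak{m}^j$ into $\mathfrak{m}^{j-1}$. Fix a local generator $\mathbf{e}$ of $\cM$, and put $y=X_0/\mathbf{e}\in\mathcal{A}$ and $u=\epsilon(y)\neq0$. Differentiating $y^{-D}$ shows that its derivatives of order at most $T$ along $W$ take values in $u^{-D-T}\cO$ on the zero section.

Let $\mathcal{F}=\bigoplus_j\cO P_j$. For $P\in\mathcal{F}$ we have $P/X_0^D=(P/\mathbf{e}^D)\,y^{-D}$ with $P/\mathbf{e}^D\in\mathcal{A}$. By the Leibniz rule, we obtain an $\cO$-linear map
$$J:\mathcal{F}\to\cO^R,\qquad P\mapsto\big(u^{D+T}J_{\alpha_i}(P)\big)_i,$$
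whose determinant is $u^{R(D+T)}\delta$.

Suppose that $P$ maps to zero in $Q_{D,M}$. As $Z$ contains the origin, $P/\mathbf{e}^D\in\mathfrak{m}^M+h\mathcal{A}$. Since $\partial_ih=0$ and $\epsilon(h)=0$, we get $\epsilon(\partial^\alpha(P/\mathbf{e}^D))\in\varpi^{M-T}\cO$ for $|\alpha|\le T$. The Leibniz rule now gives $J(P)\in\varpi^{M-T}\cO^R$.

Thus the image of $J$ in $(\cO/\varpi^{M-T})^R$ is a subquotient of $Q_{D,M}$. Let $\varpi^{e_1},\dots,\varpi^{e_R}$ be the elementary divisors of $J$. That image has length $\sum_i\max(0,M-T-e_i)$, so
$$v(\det J)=\sum_ie_i\ge R(M-T)-\length_{\cO}Q_{D,M}.$$
The lemma follows from Lemma \ref{lem:key} and $D\le T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Take $M=\lceil T\log^2D\rceil$. Since $c\ge1$ and $M\ge D$,
$$\frac{D^cM^{d-c}}{RM}\le\frac{(M/D)^{d-c-1}}{a_3D}\le\frac{(M/D)^{d-2}}{a_3D}=O\big(D^{-1/(d-1)}\log^{2d}D\big),$$
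which tends to $0$ as $D\to\infty$. So Lemma \ref{lem:lower} gives $v(\delta)\ge\frac12RT\log^2D$ for large $D$. This contradicts Lemma \ref{lem:upper}, because $\log T=O(\log D)$.
\end{proof}

\begin{remark}
The period conjectures of \cite{AF} are formulated, following \cite{Andre}, under a condition on the ramification at $p$. No such condition enters the proof above. In particular, Theorem \ref{thm:transcendence} below also applies at primes which ramify in the CM field.
\end{remark}

\section{Construction of the periods attached to CM types}

\subsection{The period of an isogeny in characteristic $p$}

\begin{definition}
Let $A_1,A_2$ have types $\Phi_1,\Phi_2$ and eigenbases $\eta_{1,t},\eta_{2,t}$. We call the two types \emph{linked} if there is a $\cK$-linear isogeny $f:\bar A_1\to\bar A_2$. In that case we define $b(\Phi_1,\Phi_2)\in\Qb_p^\times$ by
$$f^*\eta_{2,1}=b(\Phi_1,\Phi_2)\,\eta_{1,1}.$$
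\end{definition}

Since $[\cK:\Q]=2\dim\bar A_1$, the field $\cK$ is its own centralizer in $\End(\bar A_1)\otimes\Q$. So $f$ is unique up to $\cK^\times$. The $A_i$ are unique up to $\cK$-linear isogeny over $\Qb$. Hence $b(\Phi_1,\Phi_2)$ depends only on the two types, up to $\sim$.

\begin{lemma}\label{lem:properties}
Let $\Phi_1,\Phi_2$ be linked, and put $b=b(\Phi_1,\Phi_2)$.
\begin{enumerate}
\item For $t\in U$ we have $f^*\eta_{2,t}\sim b(\Phi_1^t,\Phi_2^t)\,\eta_{1,t}$.
\item If $\Phi_1=\Phi_2$, then $b\sim1$.
\item For $\tau\in W^+$ we have $\tau(b)\sim b$.
\item We have $b(-\Phi_1,-\Phi_2)\sim b^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), twist both actions of $\cK$ by $\sigma_t^{-1}$. For (2), take $A_1=A_2$ and $f=1$.

For (3), let $w=w(\tau)$. The conjugate of $f$ is an isogeny between the reductions of $\tau A_1$ and $\tau A_2$, and it pulls $\tau\eta_{2,1}$ back to $\tau(b)\,\tau\eta_{1,1}$. These are the eigenvectors of index $w$ for the types $\Phi_i^{w^{-1}}$. Now apply (1) with $t=w$.

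For (4), the dual isogeny $f^\vee:\bar A_2^\vee\to\bar A_1^\vee$ acts by the transposed matrix, so $b(-\Phi_2,-\Phi_1)\sim b$. Inverting $f^\vee$ gives the claim.
\end{proof}

\begin{lemma}\label{lem:linked}
If $\Phi_1^w=-\Phi_1$ and $\Phi_2^w=-\Phi_2$ for some $w\in\Delta$, then $\Phi_1$ and $\Phi_2$ are linked.
\end{lemma}

\begin{proof}
Over a large finite field $\mathbb{F}_q$, the Frobenius of $\bar A_i$ is an element $\pi_i\in\cK$ with $\pi_i\bar\pi_i=q$. The embeddings $\sigma_t$ inducing a given prime $\mathfrak{p}\mid p$ of $\cK$ form a coset of $\Delta$. By the Shimura--Taniyama formula \cite[Lemme 5]{Tate2}, $\mathrm{ord}_{\mathfrak{p}}\pi_i/\mathrm{ord}_{\mathfrak{p}}q$ is the proportion of this coset on which $\Phi_i=\frac12$. By hypothesis this proportion is $\frac12$.

So $\pi_1/\pi_2$ has absolute value $1$ at every place, and is a root of unity. After enlarging $\mathbb{F}_q$ we have $\pi_1=\pi_2$. The rational $\ell$-adic Tate modules are free of rank one over $\cK\otimes\Q_\ell$, so they are isomorphic compatibly with $\cK$ and Frobenius. Tate's theorem \cite{Tate1} gives a nonzero $\cK$-linear homomorphism, and any such homomorphism is an isogeny.
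\end{proof}

\begin{theorem}\label{thm:transcendence}
If $\Phi_1\neq\Phi_2$ are linked, then $b(\Phi_1,\Phi_2)$ is transcendental.
\end{theorem}

\begin{proof}
Suppose that $b=b(\Phi_1,\Phi_2)$ is algebraic. On $B=A_1\times A_2$, the nonzero class
$$\xi=\mathrm{pr}_2^*\eta_{2,1}-b\,\mathrm{pr}_1^*\eta_{1,1}\in H^1_{\dR}(B/\Qb)$$
vanishes on the graph $C\subset\bar B$ of $f$. Since $\xi$ is an eigenvector for $\cK$, the subvariety $B_0$ is stable under an order of $\cK$. So $B/B_0$ inherits an action of $\cK$, and its dimension is $0$, $\dim A_1$ or $2\dim A_1$. The first case is impossible because $\xi\neq0$. The last is impossible by Theorem \ref{thm:vanishing}.

Write the quotient map as $(q_1,q_2):A_1\times A_2\to B/B_0$. Theorem \ref{thm:vanishing} gives $\bar q_1=-\bar q_2\circ f$. So if one of $q_1,q_2$ were zero, both would be. They are therefore nonzero $\cK$-linear maps between abelian varieties of dimension $[\cK:\Q]/2$, and hence isogenies. This forces $\Phi_1=\Phi_2$, a contradiction.
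\end{proof}

\subsection{The period of an element of the Weil group}

Fix $\tau\in W^+$ and put $w=w(\tau)$. By semilinearity, $\Psi_\tau$ sends the eigenline of index $t$ to that of index $wt$. For $A$ of type $\Phi$, define $\gamma_\tau(\Phi)$ by $\Psi_\tau\eta_1=\gamma_\tau(\Phi)\eta_w$. The isogeny $\Fr$ links $\Phi$ to $\Phi^{w^{-1}}$. So (\ref{eq:relative}) and Lemma \ref{lem:properties}(1) give
\begin{equation}\label{eq:gamma}
\gamma_\tau(\Phi)\sim b(\Phi^w,\Phi).
\end{equation}
Twisting the action of $\cK$ gives
\begin{equation}\label{eq:twist}
\Psi_\tau\eta_t\sim\gamma_\tau(\Phi^t)\,\eta_{wt}\qquad\text{for all }t\in U.
\end{equation}

The next proposition is the crystalline form of the monomial relations among CM periods; compare \cite{Ogus,KO}. We include the short proof.

\begin{proposition}\label{prop:linear}
There is a $\Q$-linear map $\lambda_\tau:V^-\to\Qb_p/\Lambda$ such that $\lambda_\tau(\Phi)=\log_p\gamma_\tau(\Phi)$ for every CM type $\Phi$.
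\end{proposition}

\begin{proof}
The CM types span $V^-$, and the negative of a CM type is a CM type. So it suffices to show that a relation $\Phi_1+\dots+\Phi_j=0$ implies $\prod_i\gamma_\tau(\Phi_i)\sim1$. Here $j=2m$ is necessarily even.

Let $A_i$ have type $\Phi_i$. Consider the subspace of
$$\bigotimes_iH^1(A_i(\mathbb{C}),\Q)\subset H^{2m}\Big(\prod_iA_i(\mathbb{C}),\Q\Big)$$
on which the $j$ actions of $\cK$ coincide. Its complexification has the basis $\theta_t=\bigotimes_i\eta_{i,t}$, for $t\in U$. The relation says that each $\theta_t$ has Hodge type $(m,m)$. So the subspace, twisted by $\Q(m)$, consists of Hodge classes.

By Theorem \ref{thm:hodge}, the de Rham component of each of these classes has the form $\sum_tz_t\theta_t$ with $z_t\in\Qb$. We choose one with $z_1\neq0$. Applying $\Psi_\tau$ and comparing the coefficients of $\theta_w$, we obtain
$$\tau(z_1)\prod_i\gamma_\tau(\Phi_i)=p^{m\deg\tau}z_w.$$
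So the product is algebraic.
\end{proof}

\section{The $p$-adic $L$-function and the converse theorem}

Henceforth $\chi$ is an odd primitive character of conductor $N$ and order $n$. Note that $n$ is even. Let
$$V_\chi:=\{t\mapsto\Tr_{\Q(\chi)/\Q}(x\chi(t)):x\in\Q(\chi)\}\subset V^-.$$
This is the space of $\Q$-valued linear combinations of the conjugates of $\chi$, and it is stable under translation by $U$. We identify functions on $\mu_n$ with functions on $U$ which factor through $\chi$. Then $V_\chi$ consists of the $\Q$-valued functions on $\mu_n$ whose Fourier expansion involves only faithful characters.

\subsection{Relation of the derivative to the periods}

\begin{proposition}\label{prop:relation}
If $\cD_\chi(x)\in\Lambda$ for all $x\in\Q(\chi)$, then $\lambda_\tau$ vanishes on $V_\chi$ for every $\tau\in W^+$.
\end{proposition}

\begin{proof}
For any function $F$ on $U\cup2U$ we have
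\begin{equation}\label{eq:two}
\sum_{t\in U}\chi(t)F(2t)=\bar\chi(2)\sum_{t\in U}\chi(t)F(t).
\end{equation}
For odd $N$ this is a change of variable. For even $N$ both sides vanish, because $F(2t)$ depends only on $t$ modulo $N/2$ and $\chi$ is primitive. The same identity holds for the conjugates of $\chi$.

Let $\phi=\Tr(x\chi)\in V_\chi$. The last term in Proposition \ref{prop:derivative} contributes a rational multiple of $\log_pN$ to $\cD_\chi$. So that proposition gives
\begin{equation}\label{eq:trace}
\cD_\chi(x)\equiv\sum_{t\in U}\phi(t)g(t).
\end{equation}
Combining this with (\ref{eq:two}) and the hypothesis, we get
$$\sum_{t\in U}\phi(t)\beta(t)\equiv\cD_\chi\big((2-\bar\chi(2))x\big)\equiv0.$$
This holds for every $\phi\in V_\chi$, hence also for its translates. By (\ref{eq:twist}) and (\ref{eq:shape}),
$$\lambda_\tau\Big(\sum_{t\in U}\phi(t)\Theta^t\Big)=\sum_{m\in U}n_m\sum_{t\in U}\phi(t)\beta(mt)=0\qquad\text{in }\Qb_p/\Lambda.$$

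It remains to see that $\phi\mapsto\sum_t\phi(t)\Theta^t$ maps $V_\chi$ onto itself. After extension of scalars, (\ref{eq:theta}) and (\ref{eq:two}) show that it sends each conjugate $\psi$ of $\chi$ to
$$-(2-\bar\psi(2))B_{1,\psi}\cdot\bar\psi.$$
The scalar is nonzero, and $\bar\psi$ is again a conjugate of $\chi$. So the map is bijective.
\end{proof}

\subsection{CM types which isolate one Galois orbit of characters}

\begin{theorem}\label{thm:character}
We have $\cD_\chi(x)\in\Lambda$ for all $x\in\Q(\chi)$ if and only if $\chi(p)=1$.
\end{theorem}

\begin{proof}
Suppose that $\chi(p)=1$. Then $p\nmid N$, and each $\phi\in V_\chi$ is constant on the cosets of $\langle p\rangle$ in $U$. By the Gross--Koblitz formula \cite{GK}, the product of $\Gamma_p(\{t/N\})$ over such a coset is algebraic. So (\ref{eq:trace}) gives $\cD_\chi(x)\in\Lambda$.

Now suppose that $\chi(p)\neq1$ and that $\cD_\chi(x)\in\Lambda$ for all $x$. Then $\chi(\Delta)\neq1$; if $p\mid N$, this is because $\chi$ is primitive. By Proposition \ref{prop:relation}, every $\lambda_\tau$ vanishes on $V_\chi$.

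For each prime $\ell\mid n$ choose $z_\ell\in\mu_n$ of order $\ell$, so that $z_2=-1$. Define an operator on functions on $\mu_n$ by $(T_\ell F)(z)=F(z)-F(z_\ell z)$. With $\mathbf{1}$ the characteristic function of $\{1\}$, put
$$\phi_0:=\Big(\prod_{\ell\mid n}T_\ell\Big)\mathbf{1}.$$
The products of the $z_\ell$ over distinct sets of primes are distinct. So $\phi_0$ is nonzero and takes values in $\{0,\pm1\}$. A character of $\mu_n$ which is not faithful is trivial on some $z_\ell$, so it does not occur in $\phi_0$. Hence $\phi_0\in V_\chi$; in particular, $\phi_0$ is odd. We distinguish two cases.

\emph{Case 1: $\chi(\Delta)$ has even order.} Choose $\tau\in W^+$ such that $w=w(\tau)$ has $\chi(w)=-1$. Choose CM types $\Phi_1,\Phi_2$, factoring through $\chi$, which equal $\frac12\phi_0$ and $-\frac12\phi_0$ on the support of $\phi_0$ and agree elsewhere. Then
$$\Phi_1-\Phi_2=\phi_0,\qquad\Phi_i^w=-\Phi_i.$$
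By Lemma \ref{lem:linked} the two types are linked by an isogeny $f$. Put $b=b(\Phi_1,\Phi_2)$. Applying the identity $\Psi_\tau f^*=f^*\Psi_\tau$ to $\eta_{2,1}$ and using Lemma \ref{lem:properties}(1), we get
$$\tau(b)\,\gamma_\tau(\Phi_1)\sim\gamma_\tau(\Phi_2)\,b(-\Phi_1,-\Phi_2).$$
By parts (3) and (4) of the same lemma, $b^2\sim\gamma_\tau(\Phi_2)/\gamma_\tau(\Phi_1)$. Thus $2\log_pb=-\lambda_\tau(\phi_0)=0$ in $\Qb_p/\Lambda$, and $b$ is algebraic. This contradicts Theorem \ref{thm:transcendence}.

\emph{Case 2: $\chi(\Delta)$ has odd order.} Let $q$ be a prime dividing this order, and choose $\tau\in W^+$ such that $w=w(\tau)$ has $\chi(w)=z_q$. The function
$$\phi_1:=\Big(\prod_{\ell\mid n,\ \ell\neq q}T_\ell\Big)\mathbf{1}$$
is odd and takes values in $\{0,\pm1\}$. Its support lies in a subgroup of order prime to $q$, so it meets each coset of $\langle z_q\rangle$ at most once. As $-1\notin\langle z_q\rangle$, there is a $z_q$-invariant CM type $\Phi_0$ on $\mu_n$ which equals $-\frac12\phi_1$ on the support of $\phi_1$. Then $\Phi:=\Phi_0+\phi_1$ is a CM type, and
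$$\Phi-\Phi^w=T_q\Phi=\phi_0\neq0.$$

Write $\Phi=\Phi'+\Phi''$, where $\Phi'$ is the average of $\Phi$ over $\langle z_q\rangle$. Only characters which are nontrivial on $z_q$ occur in $\Phi''$, and $T_q$ multiplies each of them by a nonzero scalar. Since $T_q\Phi''=\phi_0$, we have $\Phi''\in V_\chi$. Hence $\lambda_\tau(\Phi'')=0$.

The function $\Phi'$ is odd and $z_q$-invariant, so it is a rational linear combination of $z_q$-invariant CM types. For each of these types $\gamma_\tau\sim1$, by (\ref{eq:gamma}) and Lemma \ref{lem:properties}(2). Hence $\lambda_\tau(\Phi')=0$ as well.

So $\lambda_\tau(\Phi)=0$, and $b(\Phi^w,\Phi)$ is algebraic by (\ref{eq:gamma}). As $\Phi^w\neq\Phi$, this again contradicts Theorem \ref{thm:transcendence}.
\end{proof}

\begin{corollary}\label{cor:nonvanishing}
Some conjugate $\chi^\rho$ of $\chi$ satisfies $L_p'(0,\chi^\rho\omega)\neq0$. If $\Q(\chi)$ has only one prime above $p$, then $L_p'(0,\chi\omega)\neq0$.
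\end{corollary}

\begin{proof}
If $\chi(p)=1$, both assertions follow from \cite{FG}. Otherwise, the vanishing of all the derivatives would give $\cD_\chi=0$, contrary to Theorem \ref{thm:character}.

If $\Q(\chi)$ has only one prime above $p$, then $\Gal(\Qb_p/\Q_p)$ permutes the conjugates of $\chi$ transitively. By Proposition \ref{prop:derivative} it permutes the derivatives in the same way, so they are all nonzero.
\end{proof}

\subsection{The converse to the Gross--Stark theorem}

\begin{theorem}\label{thm:converse}
Let $K/\Q$ be a finite abelian extension, and let $S$ be a finite set of primes containing $p$ and the primes ramified in $K$. Then $\zeta_{S,p}'(0,\sigma)\in\Lambda$ for all $\sigma\in\Gal(K/\Q)$ if and only if $\zeta_S(0,\sigma)=0$ for all $\sigma\in\Gal(K/\Q)$.
\end{theorem}

\begin{proof}
View each character $\psi$ of $\Gal(K/\Q)$ as a primitive Dirichlet character, and put $\langle\ell\rangle=\ell/\omega(\ell)$. The interpolation property gives
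\begin{equation}\label{eq:partial}
\sum_\sigma\psi(\sigma)\zeta_{S,p}(s,\sigma)=L_p(s,\psi\omega)\prod_{\ell\in S,\ \ell\neq p}\big(1-\psi(\ell)\langle\ell\rangle^{-s}\big).
\end{equation}
This is identically zero if $\psi$ is even. For odd $\psi$ put
$$e_S(\psi):=\prod_{\ell\in S,\ \ell\neq p}(1-\psi(\ell))\in\Q(\psi).$$

Differentiate (\ref{eq:partial}) at $s=0$. By (\ref{eq:value}), the terms in which an Euler factor is differentiated are linear combinations of the $\log_p\ell$. Their coefficients lie in $\Q(\psi)$ and are Galois-equivariant in $\psi$, so they become rational on taking traces. Hence for $x\in\Q(\psi)$,
$$\sum_\sigma\Tr\big(x\psi(\sigma)\big)\,\zeta_{S,p}'(0,\sigma)\equiv\cD_\psi\big(e_S(\psi)x\big).$$

As $\psi$ and $x$ vary, the functions $\sigma\mapsto\Tr(x\psi(\sigma))$ span all $\Q$-valued functions on $\Gal(K/\Q)$. So the numbers $\zeta_{S,p}'(0,\sigma)$ all lie in $\Lambda$ if and only if $\cD_\psi(e_S(\psi)x)\in\Lambda$ for all odd $\psi$ and all $x$. By Theorem \ref{thm:character}, this holds if and only if
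$$e_S(\psi)(1-\psi(p))=0\qquad\text{for every odd }\psi.$$
By (\ref{eq:value}) and (\ref{eq:partial}), the last condition says that $\sum_\sigma\psi(\sigma)\zeta_S(0,\sigma)=0$ for every character $\psi$. That is, $\zeta_S(0,\sigma)=0$ for all $\sigma$.
\end{proof}

\end{document}
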